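\documentclass{article}
\usepackage{amsthm,amssymb,amsmath}
\usepackage{enumerate}
\usepackage{geometry}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Zp}{\Z_{(p)}}
\newcommand{\calM}{\mathcal M}
\newcommand{\calG}{\mathcal G}
\newcommand{\calS}{\mathcal S}
\newcommand{\calT}{\mathcal T}
\newcommand{\calO}{\mathcal O}
\newcommand{\Gt}{\widetilde G}
\newcommand{\bfu}{\mathbf u}
\newcommand{\fe}{\mathfrak e}
\newcommand{\ff}{\mathfrak f}
\newcommand{\dia}[1]{\langle #1\rangle}
\newcommand{\psm}[1]{\left(\begin{smallmatrix}#1\end{smallmatrix}\right)}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
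\newcommand{\Mp}{\mathrm{Mp}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Div}{div}

\numberwithin{equation}{section}

\title{Theta series and modular forms of weight $1/2$\\ in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study modular forms of half-integral weight, in the sense of Katz, over rings in which the level is invertible. We prove that every form of weight $1/2$ is a combination of unary theta series, which extends the theorem of Serre and Stark to all characteristics prime to the level. Hence forms of weight $1/2$ and cusp forms of weight $3/2$ always lift to characteristic zero, unlike forms of weight one. We also classify the forms modulo $p$ that are supported on finitely many square classes, in every half-integral weight and every level prime to $p$. The main tool is the Galois action on the divisors of twisted Borcherds products.
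\end{abstract}

\tableofcontents

\section{Introduction}

This paper shows that the Serre--Stark description of modular forms of weight $1/2$ remains valid in every characteristic prime to the level.

The setting is as follows. Fix a positive integer $N$ divisible by $4$, and let $X=X_1(N)$ be the compactified modular curve over $\Z[1/N]$. We take the model classifying elliptic curves with an embedding of $\mu_N$, so that the cusp $\infty$ is rational. The function $\theta=\sum_{x\in\Z}q^{x^2}$ has no zeros in the upper half plane, and its orders of vanishing at the cusps define a $\Q$-divisor $D$ on $X$. For $\kappa\in\frac12\Z$ and a $\Z[1/N]$-algebra $R$, set
\begin{equation}
M_\kappa(N,R):=\theta^{2\kappa}\cdot H^0\big(X_R,\calO(\lfloor 2\kappa D\rfloor)\big)\ \subset\ R[[q]].
\end{equation}
For integral $\kappa$ these are Katz's modular forms on $\Gamma_1(N)$, and for $R=\C$ they are the forms of Shimura \cite{Shi}. See \cite{Ram} for the geometric theory in half-integral weight.

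If $t$ is a positive squarefree integer with $4t\mid N$, let $r_t$ be the largest integer such that $4tr_t^2\mid N$. An even function $\varphi\colon\Z/r_t\Z\to R$ determines a theta series
\begin{equation}
\theta_{t,\varphi}:=\sum_{x\in\Z}\varphi(x)\,q^{tx^2}.
\end{equation}

Serre and Stark \cite{SS} proved that these series lie in $M_{1/2}(N,\C)$ and span it. Their proof uses the denominators of Fourier coefficients at auxiliary primes and the analytic properties of Dirichlet series, and neither is available modulo $p$. Nor can one simply reduce their theorem, since $p$-torsion in $H^1(X,\calO(\lfloor 2\kappa D\rfloor))$ gives rise to forms modulo $p$ that do not lift. This group vanishes for large $\kappa$. In weight one, however, it does contain torsion, as was discovered by Mestre \cite[Appendix A]{Edi} and explored by Buzzard and Schaeffer \cite{Buz,Scha}. To my knowledge, the question has remained open in weight $1/2$.

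A related problem concerns the theorem of Vign\'eras \cite{Vig} that a complex form of half-integral weight supported on finitely many square classes is a combination of unary theta series. Forms with this property modulo $p$ are the obstacle to proving indivisibility results for class numbers and twisted $L$-values. Ono--Skinner, Bruinier and Ahlgren--Boylan \cite{OS,Bru,AB} found restrictions on the primes, Hecke eigenvalues and weights that can occur. Classifications were obtained by Ahlgren--Choi--Rouse \cite{ACR} in level four and by Dicks \cite{Dic} in level one with the eta multiplier, in each case under a bound on the weight in terms of $p$.

\begin{theorem}\label{thm:main}
Let $N$ be divisible by $4$.
\begin{enumerate}[(i)]
\item For every $\Z[1/N]$-algebra $R$, the map
\begin{equation}\label{eqn:theta map}
\bigoplus_{\substack{t\ \mathrm{squarefree}\\ 4t\mid N}}\{\text{even functions }\Z/r_t\Z\to R\}\longrightarrow M_{1/2}(N,R),\qquad(\varphi_t)\mapsto\sum_t\theta_{t,\varphi_t},
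\end{equation}
is an isomorphism.
\item Let $p\nmid N$ be a prime and let $\kappa\in\frac12+\Z$. If $f\in M_\kappa(N,\overline{\mathbb F}_p)$ is supported on finitely many square classes, then $f$ is a finite sum of series
\begin{equation}\label{eqn:general theta}
\sum_{x\in\Z}\varphi(x)\,x^i\,q^{tx^2},
\end{equation}
where $t\geq1$ and $i\geq0$ are integers, and $\varphi\colon\Z\to\overline{\mathbb F}_p$ has a period prime to $p$.
\end{enumerate}
\end{theorem}

The hypothesis in (ii) means that the nonzero exponents occurring in $f$ have finite image in $\Q^\times/\Q^{\times2}$. The series \eqref{eqn:general theta} are obtained from theta series of weight $1/2$ or $3/2$ by applying $q\frac{d}{dq}$ and taking $p$th powers, so they are themselves modular forms modulo $p$. In both parts the characteristic may divide the order of $\SL_2(\Z/N\Z)$. By Serre duality, part (i) also implies that cusp forms of weight $3/2$ lift to characteristic zero; see Corollary \ref{cor:base change}.

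The proof has two steps. We first show that a form $f$ of weight $1/2$ modulo $p$ is supported on finitely many square classes, as far as exponents prime to $p$ are concerned. Lift $f$ to a weakly holomorphic form whose principal parts are divisible by $p$. The associated Borcherds products have divisors divisible by $p$, and so give torsion points on a modular Jacobian. After a quadratic twist at an auxiliary prime $\ell$, an element of inertia at $\ell$ acts on these points by $-1$. As the Jacobian is semistable at $\ell$, their $p$-primary parts vanish. This forces congruences on the exponents of the products, which are built from the coefficients of $f$. Twisted products and their behaviour under Galois conjugation go back to Zagier \cite{Zag} and Bruinier--Ono \cite{BO}.

In the second step we classify forms with such sparse support. A Hecke relation of the kind found by Bruinier \cite{Bru} determines their coefficients away from the level. The primes dividing the level are handled by the non-splitting of the local metaplectic groups. This use of representation theory follows Deligne's appendix to \cite{SS} and Gelbart--Piatetski-Shapiro \cite{GPS}.

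Both steps use that $-1\neq1$ in the coefficient field. We make no claim in characteristic two, or in any other characteristic dividing $N$.

\section{Preliminaries}

\subsection{Notation}
\begin{itemize}
\item We write $e(z)=\exp(2\pi iz)$ and $q=e(\tau)$. The coefficient of $q^m$ in a series $f$ is $a_f(m)$, and $f$ is \emph{supported on} a set if $a_f(m)=0$ for all $m$ outside it.
\item For a series with integral exponents, $U_rf=\sum_m a_f(rm)q^m$ and $V_rf=\sum_m a_f(m)q^{rm}$.
\item We fix an odd prime $p$. Until the end of the proof of Proposition \ref{prop:field}, all levels are divisible by $4$ and prime to $p$.
\item Let $W\subset\C$ be the localization of $\Z[e(1/M):p\nmid M]$ at a maximal ideal above $p$. It is a discrete valuation ring with uniformizer $p$, and $k:=W/pW$ is an algebraic closure of $\mathbb F_p$. Every element of $\Zp^\times$ has a square root in $W^\times$.
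\item The group $\Mp_2(\R)$ consists of pairs $\big(\psm{a&b\\c&d},\phi\big)$ with $\phi(\tau)^2=c\tau+d$. It acts in weight $\kappa$ by $F|(\gamma,\phi)=\phi^{-2\kappa}\cdot F\circ\gamma$. Let $\Mp_2(\Z)\subset\calG$ be the inverse images of $\SL_2(\Z)\subset\SL_2(\Zp)$. We write $T$ and $S$ for the usual generators of $\Mp_2(\Z)$.
\item For $\gamma$ lying over $\Gamma_0(4)$, define $\nu(\gamma)$ by $\theta|\gamma=\nu(\gamma)\theta$.
\end{itemize}

\subsection{Modular forms modulo \texorpdfstring{$p$}{p}}\label{sec:mod p}

Let $Y_1(N)\subset X$ be the complement of the cusps, and put $M^!_\kappa(N,R)=\theta^{2\kappa}\calO(Y_1(N)_R)$. Since $Y_1(N)$ is affine, the reduction map
\begin{equation}\label{eqn:lift}
M^!_\kappa(N,W)\longrightarrow M^!_\kappa(N,k)
\end{equation}
is surjective. For $d\in(\Z/N\Z)^\times$, the diamond operator is $\dia d(\theta^{2\kappa}h)=\theta^{2\kappa}\cdot h\circ\gamma$, where $\gamma\in\Gamma_0(N)$ has lower right entry congruent to $d$. In particular $\dia{-1}=1$.

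It is convenient to let the level vary. Let $\calM^!_\kappa(W)$ be the space of functions $\theta^{2\kappa}h$, where $h$ is a modular function for some $\Gamma(M)$ that is holomorphic on the upper half plane and has Fourier coefficients in $W$. By the $q$-expansion principle \cite{Kat73}, these $h$ are the regular functions on the geometrically connected modular curve $Y(M)$ over $W$. We regard
\[
\calM^!_\kappa:=\calM^!_\kappa(W)\otimes_Wk
\]
as a space of series with coefficients in $k$ and exponents in $\Zp$.

The function $\theta^{24}/\Delta$ is a unit on $Y(4)$ over $W$. So for $\gamma\in\Mp_2(\Z)$, the modular function $(\theta|\gamma)/\theta$ is also a unit, and $\theta|\gamma$ has leading coefficient in $W^\times$. It follows that $\Mp_2(\Z)$ preserves $\calM^!_\kappa(W)$. This space is also preserved by the substitutions
\begin{equation}\label{eqn:subst}
\tau\mapsto t\tau+s,\qquad t\in\Zp^\times,\quad t>0,\quad s\in\Zp.
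\end{equation}
Every element of $\GL_2(\Zp)$ is the product of an element of $\SL_2(\Z)$ and an upper triangular matrix. Hence $\calG$ acts on $\calM^!_\kappa(W)$ and on $\calM^!_\kappa$. For the same reason, the subspace
\[
\calM_\kappa:=\{f\in\calM^!_\kappa:\ f|\gamma\text{ has no negative exponents for any }\gamma\in\Mp_2(\Z)\}
\]
is stable under $\calG$ and under \eqref{eqn:subst}. It is zero for $\kappa<0$. The space $M_\kappa(N,k)$ consists of those $f\in\calM_\kappa$ for which $f/\theta^{2\kappa}$ is invariant under $\Gamma_1(N)$.

\subsection{The theta operator}

The Hasse invariant has weight $p-1$ and expansion $1$ at every cusp. Its zeros are simple and are the supersingular points. Multiplication by it gives a $\calG$-equivariant inclusion $\calM_\kappa\subset\calM_{\kappa+p-1}$.

Let $\vartheta=q\frac d{dq}$. Katz \cite{Kat77} constructed a derivation on forms of integral weight that raises the weight by $p+1$ and acts as $\vartheta$ on the expansion at every cusp. He also showed that $\vartheta f\neq0$ if the weight of $f$ is prime to $p$ and $f$ is not divisible by the Hasse invariant.

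\begin{lemma}\label{lem:theta op}
Let $\kappa\in\frac12+\Z$.
\begin{enumerate}[(i)]
\item The operator $\vartheta$ defines a $\calG$-equivariant map $\calM_\kappa\to\calM_{\kappa+p+1}$.
\item If $0\neq f\in\calM_\kappa$ and $\vartheta f=0$, then $f=g^p$ for some $g\in\calM_{\kappa'}$, where $\kappa'\in\frac12+\Z$ and $0<\kappa'\leq\kappa/p$.
\end{enumerate}
\end{lemma}

\begin{proof}
The identity
\[
\vartheta f=\frac{\vartheta(f\theta)}{\theta}-\frac{f\,\vartheta(\theta^2)}{2\theta^2}
\]
shows that $\vartheta f\in\calM^!_{\kappa+p+1}$, and that $(\vartheta f)|\gamma=\vartheta(f|\gamma)$ for $\gamma\in\Mp_2(\Z)$. In particular $\vartheta f\in\calM_{\kappa+p+1}$. Equivariance for upper triangular matrices follows from $a^{p+1}\equiv a^2\pmod p$. This proves (i).

For (ii), divide by the Hasse invariant as often as possible, which can only lower $\kappa$. Then $h=f/\theta^{2\kappa}$ is nonzero at some supersingular point, so $f^2$ is not divisible by the Hasse invariant. Since $\vartheta(f^2)=0$, Katz's theorem gives $p\mid2\kappa$. Thus $\vartheta h=0$, so $h=h_1^p$ in the function field of $Y(M)_k$. The form $g=h_1\theta^{2\kappa/p}$ satisfies $g^p=f$, and is therefore holomorphic everywhere, including at the cusps.
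\end{proof}

\subsection{The metaplectic group}\label{sec:metaplectic}

Let $\Gt$ be the metaplectic double cover of $\SL_2$ of the finite ad\`eles away from $p$. For a prime $\ell\neq p$, let $\Gt_\ell\subset\Gt$ be the inverse image of $\SL_2(\Q_\ell)$. The following facts are standard; see \cite{Gel}.

The group $\calG$ is dense in $\Gt$. The groups $\{\gamma\text{ over }\Gamma(M):\nu(\gamma)=1\}$ form a basis of neighbourhoods of the identity in $\calG$, so the action of $\calG$ on $\calM^!_\kappa$ extends to a smooth action of $\Gt$. If $\kappa\notin\Z$, then the nontrivial element of the kernel of the covering acts by $-1$. Moreover:
\begin{enumerate}[(a)]
\item The groups $\Gt_\ell$ commute with each other, and the covering $\Gt_\ell\to\SL_2(\Q_\ell)$ does not split.
\item For odd $\ell$, the group $\SL_2(\Z_\ell)$ has a unique lift $K_\ell\subset\Gt_\ell$. A form is fixed by $K_\ell$ if and only if it has a level $\Gamma(M)$ with $\ell\nmid M$.
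\item The upper and lower unipotent subgroups have unique lifts $b\mapsto\bfu^\pm_\ell(b)$. The element $\bfu^+_\ell(b)$ multiplies $a_f(m)$ by $\psi_\ell(bm)$, where $\psi_\ell\colon\Q_\ell\to k^\times$ is a character with kernel $\Z_\ell$.
\end{enumerate}

By (a), a subgroup of $\Gt_\ell$ that surjects onto $\SL_2(\Q_\ell)$ is all of $\Gt_\ell$. In half-integral weight it therefore contains an element acting by $-1$.

For a compact open set $B\subset\Q_\ell$, put
\[
e_Bf=\sum_{m\in B}a_f(m)q^m.
\]
By (c) and finite Fourier inversion, $e_Bf$ is a linear combination of translates $f|\bfu^+_\ell(b)$, and $e_B$ commutes with $\Gt_{\ell'}$ for $\ell'\neq\ell$. A form is supported on a closed set $\Sigma\subset\Q_\ell$ exactly when it is killed by all $e_B$ with $B\cap\Sigma=\emptyset$. This gives:
\begin{enumerate}[(a)]
\setcounter{enumi}{3}
\item The property of being supported on a closed subset of $\Q_\ell$ is preserved by $\Gt_{\ell'}$ for $\ell'\neq\ell$. If $\ell\nmid N$, it is also preserved by the diamond operators on $M_\kappa(N,k)$, since up to scalars these are given by elements of $\prod_{\ell'\mid N}\Gt_{\ell'}$.
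\end{enumerate}

\subsection{Unary theta series}

Call $\varphi\colon\Zp\to k$ a \emph{Schwartz function} if, for some $M$ prime to $p$, it vanishes outside $M^{-1}\Z$ and has period $M$. For $\epsilon\in\{0,1\}$, let $\Theta_\epsilon$ be the span of the series
\begin{equation}
\sum_{x\in\Zp}\varphi(x)\,x^\epsilon\,q^{tx^2},
\end{equation}
where $\varphi$ is a Schwartz function and $t\in\Zp^\times$ is positive. These series are reductions of classical theta series of weight $\epsilon+\frac12$. The constants in their transformation laws, which come from Poisson summation, lie in $W$. Thus $\Theta_\epsilon\subset\calM_{\epsilon+1/2}$ is stable under $\calG$ and under \eqref{eqn:subst}.

We need one explicit case. If $\varphi(x)=\sum_{y\in M^{-1}\Z/\Z}\widehat\varphi(y)e(xy)$ is an even function on $\Z$, then
\begin{equation}\label{eqn:poisson}
\Big(\sum_{x\in\Z}\varphi(x)q^{tx^2}\Big)\Big|S=(2it)^{-1/2}\sum_{y\in M^{-1}\Z}\widehat\varphi(y)\,q^{y^2/4t}.
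\end{equation}

\subsection{Borcherds products}

Let $n\geq1$ and $\zeta=e(1/n)$. Consider the even lattice
\[
L=\Big\{\psm{z&y\\nx&-z}:x,y,z\in\Z\Big\},\qquad Q=-\det=nxy+z^2,
\]
of signature $(2,1)$. Its dual $L'$ consists of the vectors $(x,y,z)=(a/n,b/n,j/2)$ with $a,b,j\in\Z$. We label the elements of $L'/L$ by the triples
\[
\delta=(a,b,j)\in(\Z/n\Z)^2\times\Z/2\Z,\qquad Q(\delta)\equiv\frac{ab}n+\frac{j^2}4\pmod\Z.
\]
The Weil representation $\rho$ of $\Mp_2(\Z)$ on $\C[L'/L]$ is given by
\begin{equation}\label{eqn:weil}
\rho(T)\fe_\delta=e(Q(\delta))\fe_\delta,\qquad
\rho(S)\fe_\delta=\frac{e(-1/8)}{n\sqrt2}\sum_{\delta'}e(-(\delta,\delta'))\fe_{\delta'}.
\end{equation}
Let $M^!(\rho)$ be the space of weakly holomorphic forms
\[
G=\sum_{\delta,m}c_\delta(m)q^m\fe_\delta
\]
of weight $1/2$ with $G|\gamma=\rho(\gamma)G$. By McGraw's theorem \cite{McG}, applied after multiplying by a power of $\Delta$, the forms with poles of order at most a given bound have a basis with integer coefficients.

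For $s\in(\Z/n\Z)^\times$, the isometry $\iota_s(a,b,j)=(sa,s^{-1}b,j)$ of $L'/L$ commutes with $\rho$, and so acts on $M^!(\rho)$. The group $\Gamma_0(n)$ acts on $L$ by conjugation. Multiplying out the matrices shows that an element with lower right entry $d$ acts on $L'/L$ as $\iota_{d^2}$.

\begin{theorem}[Borcherds]\label{thm:borcherds}
Let $G\in M^!(\rho)$ have integer coefficients, with $c_0(0)=0$. Let $\Gamma\subset\Gamma_0(n)$ be a subgroup of finite index whose action on $L'/L$ fixes $G$. There is a meromorphic function $\Psi$ on the upper half plane with the following properties.
\begin{enumerate}[(i)]
\item Some positive power of $\Psi$ is a modular function for $\Gamma$, meromorphic at the cusps.
\item The order of $\Psi$ at each point of the upper half plane is a sum of coefficients $c_\delta(m)$ with $m<0$.
\item For some $h\in\Q$ and all $\tau$ of large imaginary part,
\begin{equation}\label{eqn:product}
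\Psi(\tau)=q^h\prod_{j\geq1}\ \prod_{b\bmod n}\big(1-\zeta^bq^j\big)^{c_{(0,b,j)}(j^2/4)}.
\end{equation}
\end{enumerate}
\end{theorem}

This is \cite[Theorem 13.3]{Bor98} for the isotropic vector $\psm{0&1\\0&0}$ and the dual vector $\psm{0&0\\1&0}$, with $\tau$ corresponding to $\psm{\tau&-\tau^2\\1&-\tau}$. Part (i) also uses that the multiplier of $\Psi$ has finite order, which is proved in \cite{Bor00}; see also \cite[Theorem A]{HM}.

\section{Twisting Borcherds products}

In this section we show that forms of weight $1/2$ modulo $p$ have sparse support. Fix a level $N$ and a prime $\ell\nmid Np$, and take $n=N\ell$. We call $G\in M^!(\rho)$ \emph{twisted} if
\begin{equation}\label{eqn:twisted}
\iota_sG=\Big(\frac s\ell\Big)G\qquad\text{for all }s\in(\Z/n\Z)^\times\text{ with }s\equiv1\pmod N.
\end{equation}
Define a linear functional on $M^!(\rho)$ by
\begin{equation}
\beta(G)=2\sum_{b\bmod n}\zeta^b\,c_{(0,b,0)}(1)+\sum_{b\bmod n}\zeta^{2b}\,c_{(0,b,1)}(1/4).
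\end{equation}
For the product \eqref{eqn:product}, this is the coefficient of $q^2$ in $-\vartheta\Psi/\Psi$.

\begin{proposition}\label{prop:beta}
Suppose $G\in M^!(\rho)$ is twisted and has coefficients in $W$. If $c_\delta(m)\in pW$ for all $\delta$ and all $m<0$, then $\beta(G)\in pW$.
\end{proposition}

\begin{proof}
We first reduce to integer coefficients. Let $\Lambda$ be the lattice of twisted forms with integer coefficients whose pole order is at most that of $G$. The conditions \eqref{eqn:twisted} are rational, so $G\in\Lambda\otimes\C$ by McGraw's theorem. The $q$-expansions of a basis of $\Lambda$ remain linearly independent modulo $p$, and hence $G\in\Lambda\otimes W$. Let $\Lambda_0\subset\Lambda$ be the kernel of the map that records the coefficients of negative index modulo $p$. As $W$ is flat over $\Z$, we have $G\in\Lambda_0\otimes W$. By linearity, we may assume that $G\in\Lambda_0$.

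By \eqref{eqn:twisted}, we have $c_0(0)=0$, and $G$ is fixed by
\[
\Gamma=\Gamma_1(N)\cap\Gamma_0(\ell).
\]
Let $\Psi$ be as in Theorem \ref{thm:borcherds}, and choose $r\geq1$ such that $\Phi=\Psi^r$ is a modular function for $\Gamma$.

Let $C/\Q$ be the compactified modular curve classifying elliptic curves with an embedding of $\mu_N$ and a subgroup of order $\ell$. Its function field consists of the modular functions for $\Gamma$ with rational $q$-expansion, and its cusps are defined over $\Q(\mu_N)$. By \cite{DR}, its Jacobian $J$ has semistable reduction at $\ell$. By \cite[Expos\'e IX]{SGA}, every element $\sigma$ of an inertia group at $\ell$ therefore satisfies
\begin{equation}\label{eqn:unipotent}
(\sigma-1)^2=0\quad\text{on }J(\overline\Q)[p^\infty].
\end{equation}

Choose such a $\sigma$ that acts on $\mu_\ell$ by a quadratic non-residue. It fixes $\mu_N$, so $\sigma\zeta=\zeta^s$ with $s\equiv1\pmod N$ and $(\frac s\ell)=-1$. By \eqref{eqn:product}, the function $\Phi$ on $C$ is defined over $\Q(\zeta)$, and \eqref{eqn:twisted} gives
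\[
\Phi\cdot\sigma\Phi=q^{2rh}.
\]
No nonconstant power of $q$ is a modular function. Thus $h=0$ and $\sigma\Phi=\Phi^{-1}$.

Since $\sigma$ fixes every cusp and negates $\Div\Phi$, the function $\Phi$ has no zeros or poles at the cusps. The upper half plane is unramified over $C$, so by Theorem \ref{thm:borcherds}(ii) all other multiplicities of $\Phi$ are divisible by $pr$. Hence
\[
\Div\Phi=pr\cdot E,\qquad\sigma E=-E,
\]
for an integral divisor $E$. Write $pr=p^ar'$ with $p\nmid r'$. The class $P$ of $r'E$ lies in $J[p^a]$ and satisfies $\sigma P=-P$. By \eqref{eqn:unipotent} we have $4P=0$, and so $P=0$.

Let $\Phi_1$ be the function with divisor $r'E$ and value $1$ at $\infty$. It is defined over $\Q(\zeta)$, and $\Phi=\Phi_1^{p^a}$. As a quotient of holomorphic modular forms with bounded denominators, $\Phi_1$ lies in the fraction field of $W[[q]]$. This ring is integrally closed and contains $\Phi$, so $\Phi_1\in1+qW[[q]]$. Therefore
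\[
\frac{\vartheta\Psi}\Psi=\frac1r\,\frac{\vartheta\Phi}\Phi=\frac p{r'}\,\frac{\vartheta\Phi_1}{\Phi_1}\in pW[[q]],
\]
and we conclude by taking the coefficient of $q^2$.
\end{proof}

We pass to scalar forms by the usual induction from $\Gamma_1(n)$; compare \cite{Sche}.

\begin{proposition}\label{prop:first}
Let $g\in M^!_{1/2}(n,W)$ satisfy $\dia sg=(\frac s\ell)g$ for all $s\in(\Z/n\Z)^\times$ with $s\equiv1\pmod N$. If the reduction of $g$ lies in $M_{1/2}(n,k)$, then $a_g(1)\in pW$.
\end{proposition}

\begin{proof}
Write $\rho=\rho_1\otimes\rho_2$, according to the factors $(\Z/n\Z)^2$ and $\Z/2\Z$ of $L'/L$. In the space of $\rho_1$, set
\[
\ff_{(c,d)}=\sum_{b\bmod n}\zeta^{-bd}\,\fe_{(c,b)},\qquad(c,d)\in(\Z/n\Z)^2.
\]
By \eqref{eqn:weil}, we have $\rho_1(T)\ff_{(c,d)}=\ff_{(c,d-c)}$ and $\rho_1(S)\ff_{(c,d)}=\ff_{(-d,c)}$. For any row vector $v$ it follows that $\rho_1(\gamma)^{-1}\ff_v=\ff_{v\gamma}$. We also have $\iota_s\ff_v=\ff_{sv}$.

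The representation $\rho_2$ is unitary, and the theta function $\sum_{j\in\Z}q^{j^2/4}\fe_j$ transforms under it. The $\fe_0$-component of this function is $\theta$. Hence $\rho_2(\gamma)\fe_0=\nu(\gamma)\fe_0$ for $\gamma$ lying over $\Gamma_0(4)$.

Let $\widetilde\Gamma_1(n)\subset\Mp_2(\Z)$ be the inverse image of $\Gamma_1(n)$. By these formulas, the sum
\[
G_g=\sum_{\gamma\in\widetilde\Gamma_1(n)\backslash\Mp_2(\Z)}(g|\gamma)\cdot\rho(\gamma)^{-1}\big(\ff_{(0,1)}\otimes\fe_0\big)
\]
is well defined and lies in $M^!(\rho)$. If $\gamma_s$ lies over $\Gamma_0(n)$ and has lower right entry congruent to $s$, then
\[
\ff_{(0,s)}\otimes\fe_0=\nu(\gamma_s)\,\rho(\gamma_s)^{-1}\big(\ff_{(0,1)}\otimes\fe_0\big).
\]
Reindexing the sum by $\gamma_s\gamma$ gives $\iota_sG_g=G_{\dia s^{-1}g}$. So $G_g$ is twisted.

The matrices $\rho(\gamma)$ have entries in $W$. Each $g|\gamma$ has coefficients in $W$, and by hypothesis those of negative index lie in $pW$. Proposition \ref{prop:beta} now gives $\beta(G_g)\in pW$.

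Only cosets over $\Gamma_0(n)$ contribute to the components $(0,b,j)$ of $G_g$. Their contribution is
\[
\sum_{d\in(\Z/n\Z)^\times}\dia dg\cdot\ff_{(0,d)}\otimes\fe_0.
\]
Thus $c_{(0,b,1)}=0$ and $c_{(0,b,0)}(1)=\sum_d\zeta^{-bd}a_{\dia dg}(1)$. It follows that $\beta(G_g)=2n\,a_g(1)$, and $2n$ is a unit in $W$.
\end{proof}

\begin{corollary}\label{cor:support}
Let $f\in M_{1/2}(N,k)$, and let $m$ be a positive integer prime to $p$. If $\ord_\ell(m)$ is odd for some prime $\ell\nmid N$, then $a_f(m)=0$.
\end{corollary}

\begin{proof}
By \eqref{eqn:lift}, we may lift $f$ to $F\in M^!_{1/2}(N,W)$. Let $m'$ be the prime-to-$\ell$ part of $m$, and put $N'=2Nm'$. The operator $U_m$ takes a form of level $N$ and character $\chi$ to a form of level $N'\ell$ and character $\chi\chi_m$, where $\chi_m$ is the character of $\Q(\sqrt m)$. This follows by applying \cite[Proposition 1.5]{Shi} one prime at a time; the proof is unaffected by poles at the cusps. For $s\equiv1\pmod{N'}$, quadratic reciprocity gives $\chi_m(s)=(\frac s\ell)$.

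So $g=U_mF$ lies in $M^!_{1/2}(N'\ell,W)$, and $\dia sg=(\frac s\ell)g$ for these $s$. The reduction of $g$ is
\[
\frac1m\sum_{b\bmod m}f\Big(\frac{\tau+b}m\Big),
\]
which lies in $\calM_{1/2}$ by Section \ref{sec:mod p}. Proposition \ref{prop:first}, with $N'$ in place of $N$, shows that $a_F(m)=a_g(1)\in pW$.
\end{proof}

\section{Forms supported on squares}

We now allow any weight $\kappa=\lambda+\frac12$ with $\lambda\in\Z$, and work at a single prime $\ell\nmid2p$. Let $\chi_4$ be the nontrivial character modulo $4$.

\begin{lemma}\label{lem:vanish}
If $f\in\calM^!_\kappa$ is fixed by $K_\ell$ and supported on $\ell\Z_\ell$, then $f=0$.
\end{lemma}

\begin{proof}
The stabilizer of $f$ in $\Gt_\ell$ contains $K_\ell$ and $\bfu^+_\ell(1/\ell)$. Their images generate $\SL_2(\Q_\ell)$. By Section \ref{sec:metaplectic}, the stabilizer contains an element acting by $-1$.
\end{proof}

\begin{proposition}\label{prop:hecke}
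Suppose $\ell\nmid N$, and let $f\in M_\kappa(N,k)$ be supported on the squares in $\Q_\ell$. Then
\begin{equation}
U_{\ell^2}f=\big(\chi_4(\ell)\ell\big)^\lambda\dia\ell f.
\end{equation}
\end{proposition}

\begin{proof}
Put $f_0=\dia\ell^{-1}f$. By Section \ref{sec:metaplectic}(d), it too is supported on squares in $\Q_\ell$. We first show that $U_{\ell^2}f_0$ is fixed by $K_\ell$. Consider
\[
f_1=e_{\ell\Z_\ell}f_0=\frac1\ell\sum_{b\bmod\ell}f_0|\bfu^+_\ell(b/\ell).
\]
The conjugates of $\bfu^-_\ell(\ell^2\Z_\ell)$ by the elements $\bfu^+_\ell(b/\ell)$ are pro-$\ell$ groups lying over $\SL_2(\Z_\ell)$. As $\ell$ is odd, they are contained in $K_\ell$. So $f_1$ is fixed by $\bfu^-_\ell(\ell^2\Z_\ell)$. By the support condition, $f_1$ is supported on $\ell^2\Z_\ell$, so it is also fixed by $\bfu^+_\ell(\ell^{-2}\Z_\ell)$. Therefore $U_{\ell^2}f_0=f_1(\tau/\ell^2)$ is fixed by $\bfu^+_\ell(\Z_\ell)$ and $\bfu^-_\ell(\Z_\ell)$, which generate $K_\ell$.

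Next, apply Shimura's formula \cite[Theorem 1.7]{Shi} for the Hecke operator $T(\ell^2)$ to a weakly holomorphic lift of $f_0$. Reducing modulo $p$, we find that
\begin{equation}\label{eqn:hecke}
U_{\ell^2}f_0+\chi_4(\ell)^\lambda\ell^{\lambda-1}\sum_m\Big(\frac m\ell\Big)a_f(m)q^m+\ell^{2\lambda-1}V_{\ell^2}\dia\ell f
\end{equation}
lies in $M^!_\kappa(N,k)$, and so is fixed by $K_\ell$. By the support condition, the sum over $m$ equals $f-V_{\ell^2}U_{\ell^2}f$. Since $U_{\ell^2}f_0$ and $f$ are fixed by $K_\ell$, so is the remaining part of \eqref{eqn:hecke}, namely
\[
V_{\ell^2}\Big(\ell^{2\lambda-1}\dia\ell f-\chi_4(\ell)^\lambda\ell^{\lambda-1}U_{\ell^2}f\Big).
\]
This form vanishes by Lemma \ref{lem:vanish}.
\end{proof}

\section{Classification I}

In this section we prove Theorem \ref{thm:main}(ii). The main point is to determine the coefficients whose index is prime to $p$.

\begin{proposition}\label{prop:depleted}
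Let $f\in\calM_{\lambda+1/2}$, and suppose that the exponents $m\in\Zp^\times$ with $a_f(m)\neq0$ lie in finitely many square classes. Write the least nonnegative residue of $\lambda$ modulo $p-1$ as $2j+\epsilon$, with $\epsilon\in\{0,1\}$. Then there is a form $\theta'\in\Theta_\epsilon$ such that
\[
\vartheta(f-\vartheta^j\theta')=0.
\]
\end{proposition}

\begin{proof}
Consider the $\Gt$-modules
\[
\calS=\bigcup_{r\geq0}\calM_{\lambda+1/2+r(p-1)},\qquad\calT=\vartheta^{j+p-1}\Theta_\epsilon\subset\calS.
\]
Explicitly, $\calT$ is spanned by the series $\sum_{x\in\Zp^\times}\varphi(x)x^\lambda q^{tx^2}$, where $\varphi$ is a Schwartz function and $t\in\Zp^\times$ is positive. The operator $\vartheta^{p-1}$ deletes the terms whose exponent is divisible by $p$, and it has the same kernel as $\vartheta$. So it suffices to prove that $\vartheta^{p-1}f\in\calT$.

Let $P$ be a finite set of primes containing $2$ but not $p$. Let $\calS_P$ consist of the $F\in\calS$ such that $\vartheta^{p-1}F=F$ and, for each $\ell\notin P\cup\{p\}$, the form $F$ is fixed by $K_\ell$ and has no exponents of odd $\ell$-adic valuation. We choose $P$ so large that $\vartheta^{p-1}f\in\calS_P$. By Lemma \ref{lem:theta op}(i) and Section \ref{sec:metaplectic}, the space $\calS_P$ is stable under $\Gt_\ell$ for $\ell\in P$. We will show that $\calS_P\subset\calT$.

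Write $e_{\ell,v}$ for the projector $e_B$ with $B=\ell^v\Z_\ell^\times$. We claim that
\begin{equation}\label{eqn:sieve}
\Big(\prod_{\ell\in P}e_{\ell,v_\ell}\Big)\calS_P\subset\calT\qquad\text{for all }(v_\ell)\in\Z^P.
\end{equation}
Let $F$ belong to the left hand side, and put $t=\prod_{\ell\in P}\ell^{v_\ell}$. The exponents of $F$ have the form $tx^2$, where $x$ is a positive integer prime to $p$ and to $P$. Hence $g(\tau)=F(\tau/t)$ has integral exponents. It also has a level $\Gamma(M)$ for some $M$ whose set of prime factors is $P$. So
\[
g=\sum_{\substack{x\geq1\\(x,Mp)=1}}a_g(x^2)\,q^{x^2}\ \in\ M_{\lambda'+1/2}(M,k)
\]
for some $\lambda'\equiv\lambda\pmod{p-1}$.

By Section \ref{sec:metaplectic}(d), Proposition \ref{prop:hecke} applies to every $\dia dg$ and every $\ell\nmid Mp$. Induction on the number of prime factors of $x$ gives
\[
U_{x^2}g=\big(\chi_4(x)x\big)^\lambda\dia xg\qquad\text{for }x\geq1\text{ with }(x,Mp)=1.
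\]
Define $\varphi(x)=\chi_4(x)^\lambda a_{\dia xg}(1)$ for integers $x$ prime to $M$, and $\varphi(x)=0$ otherwise. This function has period $M$, and $\varphi(-x)=(-1)^\lambda\varphi(x)$ because $\dia{-1}=1$. Comparing coefficients of $q$ in the last display, we get $a_g(x^2)=\varphi(x)x^\lambda$. Thus
\[
F=\frac12\sum_{x\in\Z,\ p\nmid x}\varphi(x)\,x^\lambda q^{tx^2}\in\calT,
\]
which proves \eqref{eqn:sieve}.

Suppose now that $H=\calS_P/(\calS_P\cap\calT)$ is nonzero, and take $\ell\in P$. We claim that $e_{\ell,v}H\neq0$ for some $v$. For any $F\in\calS_P$ and $b\in\Q_\ell$, the exponents of $F|\bfu^+_\ell(b)-F$ are nonzero and have only finitely many $\ell$-adic valuations. So if every $e_{\ell,v}$ killed $H$, then $\bfu^+_\ell(\Q_\ell)$ would act trivially on $H$. The kernel of the action of $\Gt_\ell$ on $H$ is a normal subgroup, and it would then surject onto $\SL_2(\Q_\ell)$. It would thus contain an element acting by $-1$, which is impossible.

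The nonzero space $e_{\ell,v}H$ is stable under $\Gt_{\ell'}$ for the other primes $\ell'\in P$, so we may repeat the argument with each of them in turn. This produces integers $v_\ell$ with $\big(\prod_{\ell\in P}e_{\ell,v_\ell}\big)H\neq0$, contrary to \eqref{eqn:sieve}. Hence $H=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(ii)]
Let $\mathcal U$ be the span of the series
\begin{equation}\label{eqn:U}
\sum_{x\in\Zp}\varphi(x)\,x^i\,q^{tx^2},
\end{equation}
where $\varphi$ is a Schwartz function, $i\geq0$, and $t\in\Zp$ is positive. This space is stable under $\vartheta$ and under taking $p$th powers. We show by induction on $\kappa=\lambda+\frac12>0$ that every $f\in\calM_\kappa$ supported on finitely many square classes lies in $\mathcal U$.

Choose $j$, $\epsilon$ and $\theta'$ as in Proposition \ref{prop:depleted}. The form $f-\vartheta^j\theta'$ is killed by $\vartheta$, and it has weight
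\[
\kappa_1=\max\Big(\kappa,\ \epsilon+\tfrac12+j(p+1)\Big).
\]
Since $\kappa\geq2j+\epsilon+\frac12$, we have $\kappa_1<p\kappa$. If $f-\vartheta^j\theta'=0$ we are done. Otherwise, Lemma \ref{lem:theta op}(ii) gives $f-\vartheta^j\theta'=g^p$, where $g$ has positive half-integral weight less than $\kappa$. The form $g$ is again supported on finitely many square classes. By induction $g\in\mathcal U$, and so $f\in\mathcal U$.

Finally, suppose that $f$ has integral exponents. Rescaling $x$ by an element of $\Zp^\times$, we may arrange in each series \eqref{eqn:U} that $t$ is a power of $p$ times a squarefree integer prime to $p$. Then $tx^2$ is an integer exactly when $x$ is. Discarding all terms with non-integral exponent leaves $f$ unchanged, and expresses it as a sum of series \eqref{eqn:general theta}.
\end{proof}

\section{Classification II}

We return to weight $1/2$. It remains to identify the level of the theta series that occur, and to pass from fields to rings.

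\begin{proposition}\label{prop:field}
The map \eqref{eqn:theta map} is an isomorphism for $R=k$.
\end{proposition}

\begin{proof}
For integer-valued $\varphi$, the series $\theta_{t,\varphi}$ lies in $M_{1/2}(N,\Z[1/N])$, by \cite{SS} and the $q$-expansion principle. So the map is defined for every $R$. It is injective because the coefficient of $q^{tx^2}$ in the image of $(\varphi_t)$ is $2\varphi_t(x)$ for all $x\geq1$.

Let $f\in M_{1/2}(N,k)$. By Corollary \ref{cor:support}, we may apply Proposition \ref{prop:depleted} with $\lambda=0$. It gives $\theta'\in\Theta_0$ with $\vartheta(f-\theta')=0$. There is no half-integer $\kappa'$ with $0<\kappa'\leq1/2p$, so Lemma \ref{lem:theta op}(ii) forces $f=\theta'$. After rescaling the variables and taking even parts, we obtain
\[
f=\sum_t\sum_{x\in\Zp}\varphi_t(x)\,q^{tx^2},
\]
where $t$ runs over finitely many squarefree integers prime to $p$, and each $\varphi_t$ is a nonzero even Schwartz function.

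For $x\neq0$ we have $a_f(tx^2)=2\varphi_t(x)$. As $f$ has integral exponents, $\varphi_t$ is supported on $\Z$. Write $\varphi_t(x)=\sum_y\widehat\varphi_t(y)e(xy)$ as in \eqref{eqn:poisson}. For $y\neq0$, the coefficient of $q^{y^2/4t}$ in $f|S$ is then $2(2it)^{-1/2}\widehat\varphi_t(y)$. On the other hand, the exponents of $f|S$ lie in $N^{-1}\Z$, since this holds for both $(f/\theta)\circ S$ and $\theta|S$.

Suppose $\widehat\varphi_t(y)\neq0$, where $y$ has order $d$ in $\Q/\Z$. Choose the representative $y=a/d$ with $a$ prime to $2td$. Then $Ny^2/4t\in\Z$ gives $4td^2\mid N$. Thus $4t\mid N$ and $d\mid r_t$. So $\varphi_t$ has period $r_t$, and $f$ lies in the image of \eqref{eqn:theta map}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(i)]
Put $\mathcal L=\calO(\lfloor D\rfloor)$. The curve $X$ is smooth and proper over $\Z[1/N]$. Every prime $p\nmid N$ is odd, so Proposition \ref{prop:field} and the theorem of Serre and Stark show that \eqref{eqn:theta map} is an isomorphism on every geometric fibre. In particular $h^0(\mathcal L)$ is the same on all fibres, and by Riemann--Roch so is $h^1(\mathcal L)$. By the theorem on cohomology and base change, $H^0(X,\mathcal L)$ and $H^1(X,\mathcal L)$ are free over $\Z[1/N]$, and their formation commutes with arbitrary base change.

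For $R=\Z[1/N]$, then, \eqref{eqn:theta map} is a map of finite free modules that is an isomorphism on all fibres. It is therefore an isomorphism, and the general case follows by tensoring with $R$.
\end{proof}

Identify a differential $F\,dq/q$ with the series $F$, and define the space of cusp forms of weight $3/2$ by
\[
S_{3/2}(N,R)=\theta^{-1}H^0\big(X_R,\Omega^1\otimes\mathcal L^{-1}\big).
\]
Over a field, these are the forms in $M_{3/2}(N,R)$ that vanish at every cusp.

\begin{corollary}\label{cor:base change}
For every $\Z[1/N]$-algebra $R$, we have
\[
M_{1/2}(N,R)=M_{1/2}(N,\Z[1/N])\otimes R,\qquad S_{3/2}(N,R)=S_{3/2}(N,\Z[1/N])\otimes R.
\]
\end{corollary}

\begin{proof}
The first equality was shown above. By Serre duality on the fibres, $h^0$ and $h^1$ of $\Omega^1\otimes\mathcal L^{-1}$ are also constant. The second equality follows in the same way.
\end{proof}

\end{document}
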